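\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Abstract Levi-flat CR manifolds with positive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all smooth compact Levi-flat CR manifolds of dimension $\geq5$ whose normal bundle is positive along the leaves. No embedding into a complex manifold is assumed. Up to a double covering, they are torus bundles over tori attached to totally real number fields. This corrects and extends a nonexistence statement of Brinkschulte. The classification fails in dimension $3$, and in every class $\mathcal C^k$ with $k$ finite.
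\end{abstract}

\section{Introduction}

A Levi-flat CR manifold $M$ of dimension $2n-1$ is given by charts $(z,t)\in\C^{n-1}\times\R$ with transition maps $(f(z,t),h(t))$, where $f$ is holomorphic in $z$. The plaques $t=\mathrm{const}$ define the Levi foliation $\F$. Its normal bundle $N=\C\otimes TM/T\F$ is called \emph{positive} if it has a metric $|\pa_t|=e^{-\varphi}$ with $\varphi$ strictly plurisubharmonic in $z$. For a hypersurface in a complex manifold, $N$ is the holomorphic normal bundle. We call $M$ coorientable if $\F$ is; this can always be achieved on a double covering.

Let $\HH$ be the upper half-plane and let $\mathsf S_n$ be the group of maps
\[
(z_j)_{j\le n}\longmapsto(a_jz_j+b_j)_{j\le n},\qquad a_j>0,\quad b_j\in\R,\quad a_1\cdots a_n=1 .
\]
It acts simply transitively on $\HH^{n-1}\times\R$. Each cocompact lattice $\Gamma\subset\mathsf S_n$ thus gives a compact Levi-flat CR manifold $M_\Gamma=\Gamma\backslash(\HH^{n-1}\times\R)$. Our main result is this.

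\begin{theorem}\label{main}
Let $M$ be a compact, connected, coorientable Levi-flat CR manifold of class $\mathcal C^\infty$ and of dimension $2n-1\ge5$. Its normal bundle is positive if and only if $M$ is smoothly CR isomorphic to some $M_\Gamma$.
\end{theorem}

The proof shows that such an $M$ is a $T^n$-bundle over $T^{n-1}$ with dense leaves. So positivity is impossible if, for instance, $M$ is not aspherical, or $\pi_1(M)$ is not solvable, or some leaf is not dense.

The ``if'' part is immediate: for $\varphi=-\log(\im z_1\cdots\im z_{n-1})$ and $t=z_n$, the form $e^{-\varphi}dt$ is $\mathsf S_n$-invariant. Lattices exist for every $n$. By Dirichlet's theorem one can take $\mathcal O_\K\rtimes U$, where $\K$ is a totally real field of degree $n$, acting through its $n$ embeddings, and $U$ is its group of totally positive units. These are the cusp groups of Hilbert modular varieties; compare \cite{Sa}. For $n=2$ the positivity of this example is pointed out in \cite{AB}.

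Lins Neto \cite{LN} and Siu \cite{Siu} excluded real-analytic, respectively smooth, closed Levi-flat hypersurfaces from $\C\mathbb P^n$, $n\ge3$. Brunella \cite{Br1} showed that in a compact K\"ahler manifold of dimension $\ge3$ the normal bundle cannot be positive if $\F$ extends holomorphically. Ohsawa \cite{O1} and Biard--Iordan \cite{BI} removed the extension hypothesis. Following a conjecture of Ohsawa, Brinkschulte \cite[Theorem 1.1]{Bri} stated the same conclusion in every complex manifold of dimension $\ge3$.

That last statement needs correction, because $M_\Gamma$ is a hypersurface in the complex manifold $\Gamma\backslash(\HH^{n-1}\times\C)$. (The step of \cite{Bri} that we cannot confirm is in the proof of Lemma 7.3, where forms are extended from shells of width $1/j$ with a bound independent of $j$.) Theorem \ref{main} lists all exceptions, and it dispenses with the ambient manifold altogether.

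The restriction on the dimension is needed: the flat circle bundles over surfaces of genus $\ge2$ in \cite[Example 4.2]{Br1} have positive normal bundle and nonsolvable fundamental group. Smoothness is needed too.

\begin{prop}\label{sharp}
For all $n\ge3$ and $2\le k<\infty$ there is a compact, connected, coorientable Levi-flat CR manifold of class $\mathcal C^k$ and dimension $2n-1$ which has positive normal bundle and whose foliation is not $\mathcal C^1$-conjugate to that of any $M_\Gamma$.
\end{prop}

\section{Sketch of the proof}

Assume that $N$ is positive. A leafwise vanishing theorem shows that $\F$ is transversely affine (section 4). We then construct a complex manifold around $M$ (section 5). There is a formal complex structure along $M$, which we correct by an iteration on shrinking domains; compare \cite{W}, and \cite{Cat} for the extension of CR structures under hypotheses on the Levi form. When $\dim M=5$, the usual estimate for $(0,2)$-forms fails at the concave boundary of a collar. We therefore solve the linearized equation only in the sense of least squares. An Agmon estimate \cite{Ag} shows that this raises the order of vanishing of the error from $k$ to $k+k^{1/3}$, which is enough for convergence.

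Next we compactify by Rossi's theorem, an idea taken from \cite{Bri}. By Brunella's argument, the result is not Moishezon (section 6). The Bergman kernels of the leaves give a line bundle on it with semipositive curvature (section 7). This curvature must be degenerate, and its kernel is a holomorphic line field transverse to the leaves (section 8). The model for this step is the treatment of Hilbert modular foliations on surfaces in \cite{Br2}; for the link between equality in the extension theorem and flatness, see \cite{In}. The line field splits the universal covering of $M$, and the number field comes from the group action (section 9), as in Ghys's work on totally geodesic foliations \cite{Gh}.

\section{Preliminaries}

From now on $M$ is as in Theorem \ref{main}, with $N$ positive. We put $m=n-1\ge2$ and $\Gamma=\pi_1(M)$, and write $\tilde M$ for the universal covering. The leaves carry the K\"ahler metric $\omega=i\pa\db\varphi$, with volume form $dV$. We abbreviate plurisubharmonic to psh. By the maximum principle,
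\begin{equation}\label{max}
\text{no function on $M$ is strictly psh along the leaves.}
\end{equation}
We shall use the following known results.

\begin{enumerate}
\item[(A)] \cite{DF} Let $i\pa\db\varphi$ be a complete K\"ahler metric in dimension $m$, with $|\pa\varphi|$ bounded. Then the $\db$-Laplacian on $(m,1)$-forms has a bounded inverse $G$ in $L^2$. The Bergman projection on $(m,0)$-forms is $P=1-\db^*G\db$, and $\|h-Ph\|\le C\|\db h\|$. The constants depend only on $m$ and $\sup|\pa\varphi|$.

\item[(B)] \cite{Bl,GZ} Let $\zeta$ be a holomorphic submersion from a Stein manifold into the unit disc. Every $L^2$ holomorphic form $f$ of top degree on $\zeta^{-1}(0)$ extends to a holomorphic section $F$ of the relative canonical bundle such that the area mean of $c\mapsto\|F\|^2_{L^2(\zeta^{-1}(c))}$ is at most $\|f\|^2$.

\item[(C)] \cite{R,AS,AG} Let $\sigma:Y\to(a_0,\infty)$ be proper and strictly psh, where $\dim Y\ge3$, and let $a>a_0\geq-\infty$. Then $\{\sigma>a\}$ is the complement of a compact set in a normal Stein space. Holomorphic sections over $\{\sigma>a\}$ of a vector bundle on $Y$ extend to $Y$.

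\item[(D)] \cite[Theorem 1.3]{P} A compact complex $n$-fold is Moishezon if some line bundle on it has a singular metric with curvature $T\ge0$ and $\int T_{ac}^n>0$.

\item[(E)] \cite{BH} On a complete simply connected Riemannian manifold, a totally geodesic foliation with integrable orthogonal distribution defines, together with the orthogonal foliation, a global product decomposition of the underlying manifold.

\item[(F)] (Caron--Carri\`ere, see \cite{Car}) A compact manifold carrying a transversely Lie flow with dense orbits is a torus.

\item[(G)] \cite{SY} A simply connected affine manifold with a complete Hessian metric develops diffeomorphically onto a convex domain.
\end{enumerate}

\section{A transverse affine structure}

\begin{prop}\label{affine}
There is a smooth submersion $t:\tilde M\to\R$, constant on the leaves, such that $t\circ\gamma=\chi(\gamma)t+b(\gamma)$ for $\gamma\in\Gamma$, with constants $\chi(\gamma)>0$ and $b(\gamma)\in\R$.
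\end{prop}

\begin{proof}
Take charts with $t_\beta=h_{\beta\alpha}(t_\alpha)$ and $h'_{\beta\alpha}>0$. The forms $d\log h'_{\beta\alpha}(t_\alpha)$ are a cocycle of leafwise constant sections of $N^*$. Write it as $a_\alpha-a_\beta$ with smooth real sections $a_\alpha$. Then $\eta=d_\F a_\alpha$ is a global closed leafwise $1$-form with values in $N^*$.

For a leafwise $(p,q)$-form $u\otimes dt$ with values in $N^*$, the integral $\int_M|u|^2e^{\varphi}dV\,dt$ is independent of the charts. The weight $e^\varphi$ has curvature $-\omega$, so the Bochner--Kodaira--Nakano identity on the leaves gives
\[
\|\db u\|^2+\|\db^*u\|^2\ge\|\pa u+\pa\varphi\wedge u\|^2+(m-p-q)\|u\|^2 .
\]
By Friedrichs' lemma this holds whenever $u,\db u,\db^*u\in L^2$. In bidegree $(0,1)$ it yields $f\in L^2$ with $\db f=\eta^{0,1}$. In bidegree $(0,0)$ it shows that $\pa f\in L^2$. In bidegree $(1,0)$ it shows that the $\db$-closed form $\eta^{1,0}-\pa f$ vanishes. Hence $d_\F f=\eta$, and we may take $f$ real. Thus $a_\alpha-f=g_\alpha(t_\alpha)dt_\alpha$, where $g_\alpha\in L^2_{loc}$ and
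\begin{equation}\label{law}
g_\alpha=(g_\beta\circ h)h'+h''/h'\qquad(h=h_{\beta\alpha}).
\end{equation}
This rule defines $g$ in every transverse coordinate, and it holds for all holonomy maps. So the singular support of $g$ is a closed union of leaves. Suppose that it contains a point $p_0$.

Since $\varphi$ is uniformly strictly psh, from each point starts a leafwise path of length $\le1$ with $\int d_\F\varphi\ge2c$, where $c>0$ is fixed. Measure the orbits of a fixed transverse vector field by $e^{-\varphi}dt$. The holonomy along such a path has derivative $\le e^{-2c}$ at the initial point, hence $\le e^{-c}$ on an arc of uniform radius. Concatenate such paths, starting at $p_0$, and call the endpoints $p_1,p_2,\dots$. Choosing $p_i,p_j$ very close with $j-i$ large, we get a holonomy contraction of an arc about $p_i$ into itself. Its fixed point is a limit of iterates of $p_i$, so it lies in the singular support.

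By Sternberg's theorem the contraction is $t\mapsto\lambda t$, $0<\lambda<1$, in a smooth coordinate on an interval $I$ about the fixed point. Now (\ref{law}) gives $\int_I|g|=\int_{\lambda^jI}|g|\to0$. So $g=0$ on $I$, a contradiction.

Therefore the $g_\alpha$ are smooth. By (\ref{law}), increasing solutions of $\tau_\alpha''=g_\alpha\tau_\alpha'$ are transverse coordinates with affine transition maps. Let $t$ be their developing map.
\end{proof}

Writing $|\pa_t|=e^{-\varphi}$ for this $t$, we regard $\varphi$ as a function on $\tilde M$ with
\begin{equation}\label{auto}
\varphi\circ\gamma=\varphi+\log\chi(\gamma).
\end{equation}

\section{Realization as a hypersurface of a complex manifold}

Let $\Gamma$ act on $\tilde M\times\R$ by $\gamma(p,y)=(\gamma p,\chi(\gamma)y)$, with quotient $Y$. The function $\rho=e^{-\varphi}y$ identifies $Y$ with $M\times\R$. Put $w=t+iy$, so that $w\circ\gamma=\chi(\gamma)w+b(\gamma)$.

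\begin{prop}\label{embed}
For every $l\ge3$, a tubular neighborhood $X$ of $M=\{\rho=0\}$ has a complex structure, with holomorphic charts of class $\mathcal C^l$, which induces the CR structure of $M$ and makes $w$ holomorphic.
\end{prop}

\begin{proof}
\emph{The equation.} Charts $(z,t)$ of $\tilde M$ give smooth charts $\zeta=(z,w)$ of $Y$. The fields $\pa/\pa z_j$ span a well-defined subbundle $H$ of $\ker dw\subset\C TY$. By a \emph{structure} $\mu$ we mean a complement of $H$ in $\ker dw$. It has a unique local frame
\[
D_\alpha=\frac{\pa}{\pa\bar\zeta_\alpha}+\sum_{j=1}^m\mu_\alpha^j\frac{\pa}{\pa z_j},\qquad 1\le\alpha\le n .
\]
In this section a \emph{$q$-form} is a section $u=\sum d\bar\zeta_I\otimes u_I$ of $\Lambda^q(\ker dw/H)^*\otimes H$. Structures form an affine space over the $1$-forms. Put
\begin{gather*}
R_\mu=\sum_{\alpha<\beta}d\bar\zeta_\alpha\wedge d\bar\zeta_\beta\otimes[D_\alpha,D_\beta],\qquad
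\D u=\sum d\bar\zeta_\alpha\wedge d\bar\zeta_I\otimes[D_\alpha,u_I],\\
[u,v]=\sum d\bar\zeta_I\wedge d\bar\zeta_J\otimes[u_I,v_J].
\end{gather*}
These are independent of the chart, because for another chart $\zeta'$ the functions $\bar\zeta'_\beta$ and $\pa\bar\zeta_\beta'/\pa\bar\zeta_\alpha$ are annihilated by $H$. The Jacobi identity and bilinearity give
\begin{equation}\label{bianchi}
\D R_\mu=0,\qquad\D^2u=[R_\mu,u],\qquad R_{\mu-u}=R_\mu-\D u+\tfrac12[u,u].
\end{equation}
We look for $\mu$ of class $\mathcal C^l$ near $M$ with $R_\mu=0$, and with $\mu_\alpha^j=0$ on $M$ for $\alpha\le m$. Near $M$, such a $\mu$ is the bundle $T^{0,1}$ of an integrable almost complex structure. The Newlander--Nirenberg theorem, in the form of \cite{NW}, then gives the proposition.

\emph{A formal solution.} Choose a real vector field $\xi_0$ on $\tilde M$ with $\xi_0t=1$ and $e^\varphi\xi_0$ invariant under $\Gamma$. For a local function $f$ on $\tilde M$, consider the formal series $\hat f=\sum(iy)^j\xi_0^jf/j!$. The equations $D_\alpha\hat z_j=0$ determine the $\mu^j_\alpha$ as formal series in $y$, which vanish at $y=0$ for $\alpha\le m$. If $f(z,t)$ is holomorphic in $z$, then $\hat f=f(\hat z,t+iy)$ by Taylor's formula, so $D_\alpha\hat f=0$. Hence this formal structure is independent of the chart. It is $\Gamma$-invariant because $y\xi_0$ is. Moreover $[D_\alpha,D_\beta]$ lies in $H$ and annihilates the $\hat z_j$, so it is zero. Borel's lemma and a partition of unity give a smooth structure $\mu_0$ with this Taylor series. Then $R_{\mu_0}$ vanishes to infinite order on $M$.

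\emph{Norms.} We work on the side $\rho>0$; the other side is treated in the same way. Put $\sigma=-\log\rho=\varphi-\log y$. Fix a finite atlas of $M$. Near a point $(z_0,t_0+iy_0)$ use the \emph{rescaled chart} $(z,w')=(z,(w-t_0)/y_0)$, on a polydisc of fixed radius. For small $\rho$, the transition maps of these charts have uniformly bounded derivatives. Patching the metrics $|dz|^2+|dw|^2/y^2$ by a partition of unity on $M$ gives a metric of bounded geometry, and metrics on the bundles above. In the rescaled charts,
\begin{equation}\label{resc}
\mu_0=O(\rho),\qquad\sigma=\varphi(z,t_0)-\log\im w'+\mathrm{const}+O(\rho),
\end{equation}
with all derivatives. Put $r=n+l+1$ and
\[
\|u\|^2_{s,k,a}=\sum_{j\le s}\int_{\sigma>a}e^{2k(\sigma-a)}|\nabla^ju|^2 .
\]
The sets $\{\sigma>a\}$ have uniformly smooth boundaries. So for $d\ge0$, $k\ge2$ and $n<s\le r$,
\begin{equation}\label{norms}
\|u\|_{s,k,a+d}\le e^{-kd}\|u\|_{s,k,a},\qquad
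\|u\otimes v\|_{s,2k,a}\le k^C\|u\|_{s,k,a}\|v\|_{s,k,a}.
\end{equation}

\emph{The iteration.} Let $C,\eps_0$ be given by Lemma \ref{step} below, and set
\[
k_{j+1}=k_j+k_j^{1/3},\qquad a_{j+1}=a_j+\frac{4+(C+1)\log k_{j+1}}{k_j}.
\]
Comparison with $\int_{k_0}^\infty k^{-4/3}\log k\,dk$ shows that $a_\infty=\lim a_j$ is finite, and that $\sum1/k_j<\eps_0$ for large $k_0$. Fix such a $k_0>l+2$. Since $R_{\mu_0}$ vanishes to infinite order, the inequality
\begin{equation}\label{ind}
\|R_{\mu_j}\|_{r-1,k_j,a_j}\le k_j^{-C-1}
\end{equation}
holds for $j=0$ if $a_0$ is large. Given (\ref{ind}), Lemma \ref{step} produces $\mu_{j+1}=\mu_j-u_j$ with
\[
\|u_j\|_{r,k_j,a_j+1/k_j}\le1/k_j,\qquad\|R_{\mu_{j+1}}\|_{r-1,k_{j+1},a_j+4/k_j}\le1 .
\]
By (\ref{norms}) this gives (\ref{ind}) for $j+1$. Also $\|\mu_{j+1}-\mu_0\|_{r,0,a_{j+1}}<\eps_0$, so the process continues. On $\{\sigma>a_\infty\}$ the $\mu_j$ converge to a structure $\mu$ with $R_\mu=0$ and $\|\mu-\mu_0\|_{r,k_0,a_\infty}<\infty$. By Sobolev's inequality, the derivatives of $\mu-\mu_0$ of order $\le l$ in the original charts are $O(\rho^{k_0-l-1})$. Hence the structures on the two sides join to one of class $\mathcal C^l$ that equals $\mu_0$ on $M$.
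\end{proof}

\begin{lemma}\label{step}
There are $C,\eps_0>0$ such that the following holds for all sufficiently large $k$ and $a$. Let $\mu$ be a smooth structure on $\{\sigma>a\}$ with $\|\mu-\mu_0\|_{r,0,a}\le\eps_0$ and $\|R_\mu\|_{r-1,k,a}\le\delta\le1$. Then there is a smooth $1$-form $u$ such that, with $k'=k+k^{1/3}$,
\[
\|u\|_{r,k,a+1/k}\le k^C\delta,\qquad\|R_{\mu-u}\|_{r-1,k',a+4/k}\le k^C\delta .
\]
\end{lemma}

\begin{proof}
Constants below are independent of $k,a,\mu$. Write $R=R_\mu$ and $\|\cdot\|=\|\cdot\|_{0,k,a}$. Take formal adjoints for this norm, and put $\Box=\D\D^*+\D^*\D$. We first show that
\begin{equation}\label{coer}
k\|v\|^2\le C\bigl(\|\D v\|^2+\|\D^*v\|^2\bigr)
\end{equation}
for compactly supported $q$-forms $v$ with $q\le n-1$. Since $n\ge3$, this includes $q=1$ and $q=2$.

Errors $O(\|v\|^2)$ are harmless for large $k$. So by a partition of unity we may work in one rescaled chart. Using orthonormal frames, we may also replace $\D$ by $\D_0=\sum e_\alpha\bar L_\alpha$, where the $e_\alpha$ are exterior multiplications and the $\bar L_\alpha$ form the dual frame of $\mu$. Then
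\[
\D_0\D_0^*+\D_0^*\D_0=\sum\bar L_\alpha\bar L_\alpha^*+\sum e_\beta^*e_\alpha[\bar L_\beta^*,\bar L_\alpha].
\]
We have $\bar L^*_\beta=-L_\beta-2kL_\beta\sigma+O(1)$, and the $L_\alpha,\bar L_\alpha$ span $\C TY$. Hence $[\bar L_\beta^*,\bar L_\alpha]$ equals $2k\sigma_{\beta\bar\alpha}$ plus a combination, with bounded coefficients, of the operators $\bar L,\bar L^*$ and $1$. Here $(\sigma_{\beta\bar\alpha})$ is the Levi matrix of $\sigma$ for the almost complex structure $\mu$. By (\ref{resc}) it is uniformly positive if $a$ is large and $\eps_0$ is small. Thus $\sum\sigma_{\beta\bar\alpha}e_\beta^*e_\alpha\ge c(n-q)$ with $c>0$. The commutator formula also gives $\|\bar Lv\|\le C(\|\bar L^*v\|+\sqrt k\|v\|)$. Therefore
\[
\|\D_0v\|^2+\|\D_0^*v\|^2\ge\|\bar L^*v\|^2+2ck\|v\|^2-C\|v\|\bigl(\|\bar L^*v\|+\sqrt k\|v\|\bigr),
\]
and (\ref{coer}) follows. Integrability of $\mu$ was not used.

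The operator $\Box$ is uniformly elliptic. In rescaled charts, its coefficients of order $j$ are $O(k^{2-j})$ in the Sobolev space $H^{r-2}$, and $r-3>n$. Interior estimates on balls of radius comparable to $1/k$ give
\begin{equation}\label{ell}
\|v\|_{s,k'',a'+1/k}\le k^C\bigl(\|\Box v\|_{s-2,k'',a'}+\|v\|_{0,k'',a'}\bigr)
\end{equation}
for $s\in\{r-1,r\}$, $0\le k''\le2k$ and $a'\ge a$.

By (\ref{coer}) for $q=1$ and the Lax--Milgram lemma, the Dirichlet problem $\Box u=\D^*R$ on $\{\sigma>a\}$ has a solution with $\|u\|\le C\delta$. It is smooth, and (\ref{ell}) gives the first assertion.

Put $S=R-\D u$. Then $\D^*S=\D\D^*u$, and $\D S=-[R,u]$ by (\ref{bianchi}). Hence
\[
\Box S=[R,\D^*u]-\D^*[R,u].
\]
The right side is bilinear in $R$ and $u$. By (\ref{norms}) we get
\[
\|S\|_{0,k,a+1/k}\le k^C\delta,\qquad\|\Box S\|_{r-3,2k,a+1/k}\le k^C\delta .
\]
For a real Lipschitz function $\phi$ of compact support, integration by parts gives
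\[
\|\D(\phi S)\|^2+\|\D^*(\phi S)\|^2\le\re\langle\Box S,\phi^2S\rangle+C\bigl\||d\phi|S\bigr\|^2 .
\]
With (\ref{coer}) for $q=2$ this yields
\begin{equation}\label{agmon}
k\|\phi S\|^2\le C\|\phi\Box S\|^2+C\bigl\||d\phi|S\bigr\|^2 .
\end{equation}
By cutting off at infinity, (\ref{agmon}) extends to
$\phi=\kappa(k(\sigma-a))\min(e^{k^{1/3}(\sigma-a)},T)$, where $\kappa$ is a cut-off function with $\kappa=0$ on $(-\infty,2]$ and $\kappa=1$ on $[3,\infty)$. Where $\sigma\le a+3/k$ we have $|d\phi|\le Ck$. Elsewhere $|d\phi|^2\le Ck^{2/3}\phi^2$, and this part is absorbed on the left. Letting $T\to\infty$ gives $\|S\|_{0,k',a+3/k}\le k^C\delta$. By (\ref{ell}), $\|S\|_{r-1,k',a+4/k}\le k^C\delta$. Finally $R_{\mu-u}=S+\frac12[u,u]$, and (\ref{norms}) bounds the last term.
\end{proof}

Until the last step of the proof of Theorem \ref{main} we fix $l$ and use the smooth structure of the complex manifold $X$. In it, $M=\{\im w=0\}$ is real-analytic. We replace $\varphi$ by a $\mathcal C^2$-close smooth function on the universal covering of $X$ that still satisfies (\ref{auto}).

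\section{A compactification}

\begin{prop}\label{compact}
After shrinking, $X$ is an open subset of a compact complex manifold $\hat X$, which contains a normal crossing divisor $E$ disjoint from $M$ with the following properties. Put $X_0=\hat X\setminus E$ and let $Z$ be its universal covering.
\begin{enumerate}
\item[(i)] $\pi_1(X_0)=\Gamma$. Each of the two components of $X_0\setminus M$ is a normal Stein space minus a finite set.
\item[(ii)] $w$ extends to an equivariant holomorphic submersion $w=t+iy:Z\to\C$, and $\tilde M=\{y=0\}$.
\item[(iii)] $\varphi$ extends to $Z$ so that $\sigma=\varphi-\log|y|$ is a strictly psh function on $X_0\setminus M$. It tends to $+\infty$ at $M$ and to $-\infty$ at $E$, and $\pa\sigma$ is bounded for the metric $i\pa\db\sigma$. In particular this metric is complete.
\item[(iv)] $\chi$ defines a flat line bundle $\hat N$ on $\hat X$. The local branches of $y$ near $E$ are $O(1/d_E)$, where $d_E$ is the distance to $E$.
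\end{enumerate}
\end{prop}

\begin{proof}
Near $M$ we have $i\pa\db\sigma=i\pa\db\varphi+i\,dw\wedge d\bar w/4y^2$. As in \cite{Br1}, this is positive, and $\pa\sigma$ is bounded for it. By (C) we can attach normal Stein spaces $S^\pm$ to the two sides of $M$ and obtain a compact space. Let $\Sigma\subset S^+\cup S^-$ be a finite set containing the singular points. Let $\hat X$ be a resolution, isomorphic off $\Sigma$, in which $\Sigma$ becomes a normal crossing divisor $E$.

Extend $\sigma$ from a smaller collar to $S^\pm$ by a regularized maximum with $\eps\sigma_0+\mathrm{const}$, where $\sigma_0$ is strictly psh on $S^\pm$. At each point of $\Sigma$ add a small multiple of a cut-off of $-\log(-\log|\zeta|^2)$, where $\zeta$ is a local embedding. Then $\sigma$ has the properties in (iii).

The critical points of a Morse perturbation of $-\sigma$ have index $\ge n\ge3$, so $\pi_1(X_0)=\pi_1(M)$. Now $(w,1)$ is a holomorphic section, near $M$, of a flat vector bundle on $X_0$. It extends by (C). Suppose that $y$ has zeros outside $\tilde M$. Their image in $X_0$ is closed and stays away from $M$, so $\sigma$ attains a maximum on them at some point $p$. But they contain the germ of the hypersurface $w=w(p)$, on which $\sigma$ is strictly psh. This is impossible, so $\tilde M=\{y=0\}$. We extend $\varphi$ as $\sigma+\log|y|$.

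On a punctured polydisc along $E$, the multivalued function $w$ takes values in a half-plane. By the Schwarz lemma, $\log|y|$ is Lipschitz and $dw/y$ is bounded for the Poincar\'e metric. Hence $\chi$ is trivial on small loops about $E$, which gives (iv), and $dw$ is a meromorphic section of $\Omega^1_{\hat X}\otimes\hat N$. Its zero set in $X_0$ thus has finitely many irreducible components. They stay away from $M$, so they are points, by the maximum principle for $\sigma$. Adding these points to $\Sigma$ gives (ii).
\end{proof}

\begin{prop}\label{notbig}
If a line bundle on $\hat X$ has a singular metric with curvature $T\ge0$, then $T$ is not strictly positive on any nonempty open set.
\end{prop}

\begin{proof}
Otherwise $\hat X$ is Moishezon by (D), so it satisfies the $\pa\db$-lemma \cite{DGMS}. Take a smooth function $\varphi_1$ satisfying (\ref{auto}) on the universal covering of $\hat X$. The form $i\pa\db\varphi_1=d(i\db\varphi_1)$ is exact on $\hat X$. Subtracting a function on $\hat X$, we can therefore make $\varphi_1$ pluriharmonic. Then $\varphi-\varphi_1$ contradicts (\ref{max}).
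\end{proof}

\section{Variation of the Bergman kernel}

On the fibers $L_c=w^{-1}(c)\subset Z$, the metrics $\omega=i\pa\db\varphi$ are complete and $|\pa\varphi|$ is uniformly bounded. So (A) provides operators $G_c,P_c$ with uniform bounds. Let $\mathcal K$ be the relative canonical bundle of $w$. It descends to $X_0$, where $F\mapsto F\wedge dw$ identifies it with $K_{\hat X}\otimes\hat N$. Let $\mathcal H_c$ be the space of $L^2$ holomorphic $m$-forms on $L_c$, with norm $\|\cdot\|_c$. The Bergman kernel
\[
B(p)=\sup\{|f(p)|^2:\ f\in\mathcal H_{w(p)},\ \|f\|_{w(p)}\le1\}
\]
is a $\Gamma$-invariant section of $|\mathcal K|^2$. In holomorphic charts $(z,w)$ we view it as a function and put $\psi=\log B$.

Let $D\subset\C\setminus\R$ be a disc or a half-plane, and $c\in D$. Let $\nu_{D,c}$ be the pull-back of the normalized area measure of the unit disc under a conformal map taking $c$ to $0$. Every $f\in\mathcal H_c$ extends to a holomorphic section $F$ of $\mathcal K$ over $w^{-1}(D)$ with
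\begin{equation}\label{ext}
\int_D\|F\|_x^2\,d\nu_{D,c}(x)\le\|f\|_c^2 .
\end{equation}
Indeed, by Baire's theorem there is a holomorphic function on $S^\pm$ that vanishes on $\Sigma$, but not identically on any component of $L_c$. The complement of its zeros is a Stein manifold. So is the preimage of this complement in $w^{-1}(D)$, since coverings of Stein manifolds are Stein. Apply (B) there. The resulting $L^2$ section extends across the zeros.

In a chart at $\tilde M$, we say that a function $u$ on $\{y\ne0\}$ \emph{has no jump} if, as $\eps\downarrow0$, the function $u(z,t+i\eps s)$ of $(z,t,s)$ converges in $L^1_{loc}(\{s\ne0\})$ to a function independent of $s$. Such functions form a module over the continuous functions. They are locally integrable across $\tilde M$, as one sees by summing over dyadic strips. If $\kappa\in\mathcal C_c^\infty(\R)$ equals $1$ near $0$ and $\kappa_\eps=\kappa(y/\eps)$, then
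\begin{equation}\label{jump}
\int u\,\theta\,\pa_y\kappa_\eps\longrightarrow0\qquad\text{for every test function }\theta .
\end{equation}

\begin{prop}\label{psh}
The functions $\psi$, $\psi_{z_j}$ and $\psi_{z_j\bar z_k}$ are finite and continuous. Moreover $\psi$ is psh on all of $Z$ and strictly psh on the fibers, and the $\psi_{w\bar z_k}$ have no jump.
\end{prop}

\begin{proof}
For small $\eps$, the function $\exp(-e^{-\eps\varphi})$ is bounded and strictly psh on each fiber. By H\"ormander's estimate on complete K\"ahler manifolds, $\mathcal H_c$ generates all $1$-jets. So $B>0$, and $\psi$ is strictly psh on the fibers.

In a chart, fix $\lambda\in\C^{m+1}\setminus0$. Let $Q(z,c)$ be the squared norm of the functional $\ell_z(f)=\lambda_0f(z)+\sum\lambda_jf_{z_j}(z)$ on $\mathcal H_c$. By polarization, $B$, $B_{z_j}$, $B_{\bar z_k}$ and $B_{z_j\bar z_k}$ are linear combinations of such functions $Q$. By the mean value formula, $\ell_z(f)=\langle f,\delta_z\rangle$ for a smooth $(m,0)$-form $\delta_z$ with compact support in the plaque, smooth in $z$ and independent of $c$. Thus $Q(z,c)=\|P_c\delta_z\|_c^2$.

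By Montel's theorem and Fatou's lemma, $Q$ is upper semicontinuous. Conversely, let $f\in\mathcal H_c$. By completeness there is a smooth section $h$ of $\mathcal K$ with compact support in $Z$ such that $\|h-f\|_c+\|\db h\|_c<\eps$. For $x$ near $c$, (A) gives $\|P_xh-h\|_x\le C\eps$. Testing $\ell_z$ on $P_xh$ shows that $Q$ is lower semicontinuous.

Off $\tilde M$ we follow the proof of Berndtsson's theorem \cite{Be} given in \cite{GZ}. Let $z(x)$ be an affine function. Take a unit vector of $\mathcal H_c$ that is extremal for $\ell_{z(c)}$, and extend it by (\ref{ext}) over a small disc centered at $c$. Average the inequality
\[
\log Q(z(x),x)\ge\log|\ell_{z(x)}(F|_{L_x})|^2-\log\|F\|_x^2
\]
and use Jensen's inequality. This shows that $\log Q(z(x),x)$ is subharmonic. In particular, off $\tilde M$, $\psi$ is psh and $Q$ is subharmonic in $w$.

By Lemma \ref{diff} below, $\eps^{-1}(Q(z,t+\eps h)-Q(z,t))-A_{z,t}(h)$ tends to $0$ in $L^1_{loc}$ as a function of $(z,t,h)$. It is subharmonic in $h\notin\R$. For subharmonic functions, the $L^1$ norm controls the $L^1$ norm of the gradient on compact subsets. Hence $Q_w(z,t+\eps h)$ converges in $L^1_{loc}(\{\im h\ne0\})$ to a function of $(z,t)$. Translations in $t$ are continuous on $L^1$, so $Q_w$ has no jump. The same follows for $\psi_w$, $\psi_y$ and $\psi_{w\bar z_k}$.

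Finally let $\Delta$ be the Laplacian in a constant complex direction, and let $\theta\ge0$ be a test function. Then $\int\psi\,\Delta(\theta(1-\kappa_\eps))\ge0$. In $\int\psi\,\Delta(\theta\kappa_\eps)$, integrate the term containing $\pa_y^2\kappa_\eps$ by parts once. By (\ref{jump}) for $\psi$ and $\psi_y$, the whole integral tends to $0$. So $\psi$ is psh across $\tilde M$.
\end{proof}

\begin{lemma}\label{diff}
In a small chart at $\tilde M$ there are $\R$-linear maps $A_{z,t}:\C\to\R$, integrable in $(z,t)$, such that
\[
\int|Q(z,t+h)-Q(z,t)-A_{z,t}(h)|\,dV(z)\,dt=o(|h|)\qquad(h\in\C,\ h\to0).
\]
\end{lemma}

\begin{proof}
On $L_t$ put $\delta=\delta_z$, $g=G_t\db\delta$ and $J=\sum_{j\le2}(|\nabla^jg|^2+|\nabla^j\delta|^2)$. The leaves of $\tilde M$ have bounded geometry, so $\int_{L_t}J\,dV\le C$. We claim that, uniformly in $z$,
\begin{equation}\label{mass}
\int dt\int_{L_t}e^{-\varphi}J\,dV\le C .
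\end{equation}
We use the mass transport principle. Let $k(p,q)$ be the squared norm of the kernel of $G_t$ if $p,q$ lie in one leaf of $\tilde M$ at distance $>1$, and $0$ otherwise. It is symmetric and $\Gamma$-invariant. It is measurable, because for test forms $a,b$ on $\tilde M$ the expression $\langle G_ta,a\rangle_t=\sup_b(2\re\langle a,b\rangle_t-\langle G_t^{-1}b,b\rangle_t)$ is lower semicontinuous in $t$. If $a\in L^2$ vanishes on the unit ball about $p$, then $G_ta$ is harmonic there, so $|G_ta(p)|\le C\|a\|$. Hence $\int k(p,q)\,dV(q)\le C$.

By (\ref{auto}), the measure $k(p,q)e^{-\varphi(q)}dV(p)\,dV(q)\,dt$ is invariant under the diagonal action of $\Gamma$. Let $\Omega\Subset\tilde M$ be a fundamental domain. Then $\{p\in\Omega\}$ and $\{q\in\Omega\}$ are both fundamental domains for the diagonal action. They have equal measure, and the measure of the second is finite. At distance $>1$ from $\operatorname{supp}\delta$ we have $|g(q)|^2\le C\int_{\operatorname{supp}\delta}k(p,q)\,dV(p)$, while $\varphi$ is bounded at distance $\le1$. This proves (\ref{mass}) with $|g|^2$ in place of $J$. Interior elliptic estimates give (\ref{mass}), since $|d\varphi|$ is bounded on the leaves.

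Near $\tilde M$ choose real vector fields $W_h$, depending $\R$-linearly on $h\in\C$, with $dw(W_h)=h$ and $e^\varphi W_h$ invariant under $\Gamma$. We can arrange that $W_hz=0$ in our chart. The time-one map $\Phi_h$ of $W_h$ is defined on the part of $L_t$ where $r:=|h|e^{-\varphi}$ is less than some $\eps_1>0$. It embeds this part into $L_{t+h}$ and moves points a bounded distance. Also $\gamma\Phi_h=\Phi_{\chi(\gamma)h}\gamma$.

For an $(m,q)$-form $a$ on $L_t$, let $T_ha$ be the $(m,q)$-part of $(\Phi_h)_*(\kappa(r)a)$, extended by zero. Here $\kappa$ equals $1$ near $0$ and is supported in $r\le\eps_1/2$. Put
\[
f_h=T_h\delta-\db^*T_hg .
\]
Then $f_0=P_t\delta$. For small $h$ we have $T_h\delta=\delta$ in the chart. By completeness $\db^*T_hg$ is orthogonal to $\mathcal H_{t+h}$. Thus (A) gives
\[
Q(z,t+h)=\|P_{t+h}f_h\|^2=\|f_h\|^2+O(\|\db f_h\|^2).
\]

Pulled back by $\Phi_h$, the forms $f_h$ and $\db f_h$ are linear differential expressions of order $\le2$ in $(\delta,g)$. Their coefficients are smooth in $h$ and vanish for $r\ge\eps_1/2$. By equivariance and the compactness of $M$, their $h$-derivatives of order $j$ are $O(e^{-j\varphi})$. Since $\db f_0=0$, we get $\|\db f_h\|^2\le C\int_{L_t}\min(1,r^2)J\,dV$. Likewise $\|f_h\|^2=\int_{L_t}e_h\,dV$, where the density $e_h$ has $h$-derivatives of order $j\le2$ bounded by $Ce^{-j\varphi}J$. Let $A_{z,t}$ be the integral of its differential at $h=0$, which is integrable by (\ref{mass}). Taylor's formula gives
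\[
|Q(z,t+h)-Q(z,t)-A_{z,t}(h)|\le C|h|\int_{L_t}\min(1,|h|e^{-\varphi})\,e^{-\varphi}J\,dV .
\]
The lemma follows from (\ref{mass}) by dominated convergence.
\end{proof}

\section{A holomorphic vector field transverse to the leaves}

Let $p\in Z$ lie over a small neighborhood of $E$, and let $0<\eps\le1/2$. By the Schwarz lemma, $|w-w(p)|<\eps|y(p)|$ on a coordinate ball about $p$ of radius comparable to $\eps\,d_E(p)$. For a holomorphic section $F$ of $\mathcal K$, the mean value inequality on this ball gives
\begin{equation}\label{temp}
\frac{|F\wedge dw|^2}{y^2}(p)\le\frac{C_\eps}{d_E(p)^{2n}}\int_{|x-w(p)|<\eps|y(p)|}\|F\|_x^2\,\frac{dA(x)}{(\im x)^2}.
\end{equation}
The left side is measured in a smooth metric of $\hat X$. Together with (\ref{ext}) this shows that $B|dw|^2/y^2=O(d_E^{-2n})$. By Proposition \ref{compact}(iv), any $\Gamma$-invariant section of $|\mathcal K|^2$ with psh logarithm and with this growth defines a semipositively curved singular metric on $K_{\hat X}\otimes\hat N\otimes\mathcal O((n+1)E)$. So Proposition \ref{notbig} applies to it.

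\begin{prop}\label{field}
There is a vector field $\xi$ on $\tilde M$ such that $\xi t=1$, the field $e^\varphi\xi$ is $\Gamma$-invariant, and the local flow of $\xi$ preserves the complex structures and the Bergman metrics of the leaves.
\end{prop}

\begin{proof}
We work on $\{y>0\}$; the other side is the same. Let $D\subset\HH$ and $c\in D$. Let $\mathcal Ef$ be the extension of $f\in\mathcal H_c$ with least norm in (\ref{ext}). Then $\mathcal E$ is linear and of norm $\le1$. For $p\in L_c$ let $f_p\in\mathcal H_c$ be a unit vector with $|f_p(p)|^2=B(p)$. For $F=\mathcal Ef_p$, Lemma \ref{mean} below and Jensen's inequality give
\[
0\le\int\log\|F\|_x^2\,d\nu_{D,c}\le\log\int\|F\|_x^2\,d\nu_{D,c}\le0 .
\]
Hence $\|\mathcal Ef_p\|_x=1$ for almost all $x$. The nonnegative operator $1-\mathcal E^*\mathcal E$ therefore annihilates the $f_p$, which span a dense subspace. So $\mathcal E$ is an isometry. For every holomorphic section $F$ over $w^{-1}(D)$ with $\|F\|_c<\infty$, it follows that
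\begin{equation}\label{sub}
\|F\|_c^2\le\int_D\|F\|_x^2\,d\nu_{D,c}(x).
\end{equation}

Let $\mathcal V$ be the set of holomorphic sections $F$ over $\{y>0\}$ for which $\|F\|_x$ equals a finite constant $\|F\|$ almost everywhere. For $F,F'\in\mathcal V$ put $k(x)=\langle F,F'\rangle_x$. Apply (\ref{sub}) to $F+\lambda(w-c)F'$ on a disc of radius $\eps$ about $c$, and let $\lambda\in\C$ tend to $0$. For almost all $c$ we get
\[
\int_{|x-c|<\eps}(\bar x-\bar c)\,k(x)\,dA(x)=0 .
\]
Dividing by $\eps^4$ and letting $\eps\to0$ gives $\pa k/\pa x=0$ as a distribution. Exchanging $F$ and $F'$ gives the same for $\bar k$. So $k$ is constant, and $\mathcal V$ is a vector space. It is closed in the Bergman space defined by $\nu_{\HH,i}$, hence it is a separable Hilbert space.

By Fatou's lemma, $\|F\|_x\le\|F\|$ for all $x$ and all $F\in\mathcal V$. Thus $|F|^2\le\|F\|^2B$. Equality holds at $p$ for $\mathcal Ef_p$, formed with $D=\HH$. Consequently $B=\sum|F_j|^2$ for an orthonormal basis $(F_j)$ of $\mathcal V$.

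So $i\pa\db\psi$ is smooth off $\tilde M$. By Propositions \ref{psh} and \ref{notbig} its rank there is exactly $m$. Where $F_i\ne0$, its kernel is the common kernel of the holomorphic forms $d(F_j/F_i)$. It is therefore spanned by a holomorphic vector field $V=\pa_w+\sum v^j\pa_{z_j}$, where
\[
\sum_jv^j\psi_{z_j\bar z_k}=-\psi_{w\bar z_k}.
\]
By Proposition \ref{psh} the $v^j$ have no jump. By (\ref{jump}) they satisfy $\db v^j=0$ across $\tilde M$. Thus $V$ is holomorphic on $Z$.

The field $\xi=V+\bar V$ satisfies $\xi w=1$, so it is tangent to $\tilde M$, and $e^\varphi\xi$ is invariant. Its flow is holomorphic. Off $\tilde M$ the flow preserves the closed form $i\pa\db\psi$, whose kernel contains $\xi$. By continuity it preserves the Bergman metrics of the fibers in $\tilde M$ too.
\end{proof}

\begin{lemma}\label{mean}
Let $F$ be a holomorphic section of $\mathcal K$ over $w^{-1}(D)$ with $\int\|F\|^2_x\,d\nu_{D,c}<\infty$, and let $p\in L_c$. Then
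\[
\log\frac{|F(p)|^2}{B(p)}\le\int_D\log\|F\|_x^2\,d\nu_{D,c}(x).
\]
\end{lemma}

\begin{proof}
Let $D'\Subset D$ be a hyperbolic disc of $D$ centered at $c$ such that $\|F\|_x^2$ is integrable on $\pa D'$; almost every radius will do. Let $h$ be the Poisson integral on $D'$ of $\log(\|F\|^2_x+\eps)$. It suffices to prove $|F(p)|^2e^{-h(c)}\le B(p)$, for we may then let $\eps\to0$ and integrate over the radius.

Suppose that this fails. The function $\beta=\exp(-e^{-\eps'\sigma})-1$ is bounded, negative and strictly psh for small $\eps'$. For small $\tau>0$, the section $B_1=|F|^2e^{-h\circ w+\tau\beta}$ on $w^{-1}(D')$ exceeds $B$ on a nonempty open set $O$. On $O$, $\log B_1$ is smooth and strictly psh. Since $\|F\|_x$ is lower semicontinuous and $|F|^2\le\|F\|_w^2B$, we have $B_1<B$ near every point of $w^{-1}(\pa D')$. So $\max(B,B_1)$ extends by $B$ to a continuous section $B_2$ on $Z$ with psh logarithm.

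We claim that $O\cap\{\sigma\ge a\}$ is relatively compact in $\{y>0\}$ for every $a$. Cover $\tilde M\cup\{\sigma\ge a\}$ by the $\Gamma$-translates of finitely many charts. Let $q\in w^{-1}(D')$ with $\sigma(q)\ge a$. In one of these charts, consider the polydisc $|z-z(q)|<\eps''$, $|w-w(q)|<\eps''y(q)$, with $\eps''$ small and fixed. By the mean value inequality, $|F(q)|^2/B(q)$ is at most a constant times the integral of $|F\wedge dw|^2/y^2$ over this polydisc. The polydiscs lie over a fixed compact subset of $D$, and their diameters in the complete metric $i\pa\db\sigma$ are bounded. So the integrals tend to $0$ as $q\to\infty$. Since $h\ge\log\eps$, the claim follows.

Therefore $B_3=\sup_{\gamma\in\Gamma}\gamma^*B_2$ equals $B$ near $M$ and is locally a finite maximum. Its logarithm is psh, and strictly psh where $B_3>B$. By (\ref{temp}), $B_3|dw|^2/y^2=O(d_E^{-2n})$. This contradicts Proposition \ref{notbig}.
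\end{proof}

\section{Identification with a model}

\begin{prop}\label{model}
There is a CR isomorphism $\tilde M\cong\HH^m\times\R$, with second component $t$, which takes $\xi$ to $\pa_t$ and $\Gamma$ to a cocompact lattice of $\mathsf S_n$. The group $U=\chi(\Gamma)$ generates a totally real field of degree $n$.
\end{prop}

\begin{proof}
\emph{Step 1: a product decomposition.} Give the leaves their Bergman metrics and declare $e^\varphi\xi$ to be a unit normal. The leaves are then totally geodesic. By (E), $\tilde M=L\times I$, where $L$ is a simply connected K\"ahler manifold and $I$ is an interval with coordinate $t$. The group $\Gamma$ acts diagonally, and on $L$ by holomorphic isometries.

No point $t_0\in\R$ is fixed by $\Gamma$. Indeed, if $t_0\in I$, we would get a compact leaf with the exact K\"ahler form $d(i\db\varphi)$. If $t_0\notin I$, the function $\varphi-\log|t-t_0|$ would contradict (\ref{max}). In particular $I=\R$.

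\emph{Step 2: a torus.} Let $\mathsf G$ be the closure of the image of $\Gamma$ in the isometry group of $L$. Let $A$ be its identity component, $\fa$ the Lie algebra of $A$, and $\Gamma_0\subset\Gamma$ the preimage of $A$. An orbit map $\mathsf G\times\R\to L\times\R$ is proper and equivariant. So $\Gamma\backslash(\mathsf G\times\R)=\Gamma_0\backslash(A\times\R)$ is a compact manifold. The lines $\{a\}\times\R$ define a transversely Lie flow on it, with dense orbits. By (F), $\Gamma_0$ is abelian, and hence so is $A$.

If an element of $\Gamma_0$ had a unique fixed point in $\R$, then $\Gamma$ would fix it, since $\Gamma_0$ is abelian and normal. So $\Gamma_0$ acts on $\R$ by translations and is a lattice in $A\times\R$. Write
\[
\mathbb T=(A\times\R)/\Gamma_0=(\fa\oplus\R)/\Lambda .
\]
Averaging $\varphi$ over this torus preserves (\ref{auto}), because $\Gamma$ normalizes $A\times\R$. So we may assume that $\varphi$ is an $A$-invariant strictly psh function on $L$.

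Put $\alpha=\frac i2(\db-\pa)\varphi$, so that $\omega=d\alpha$. Define the $\Gamma$-equivariant moment map $\eta:L\to\fa^*$ by $\eta_v=\alpha(v)$ for $v\in\fa$. Then $d\eta_v=-\iota_v\omega$. Since $\eta$ is $A$-invariant, the orbits of $A$ are isotropic.

\emph{Step 3: a number field.} The maps $\Ad_\gamma\oplus\chi(\gamma)$ preserve $\Lambda$. Let $\K$ be the $\Q$-algebra that they generate in $\operatorname{End}\Lambda_\Q$. The line $0\oplus\R$ is dense in $\mathbb T$, so a rational endomorphism vanishing on it is zero. Hence the eigenvalue on this line embeds $\K$ into $\R$. So $\K=\Q(U)$ is a number field, $U$ consists of units, and $\chi(\gamma)$ determines $\Ad_\gamma$.

We claim that $\dim_\K\Lambda_\Q=1$. Otherwise, for every embedding $\tau:\K\to\C$ there is $v_\tau\in\fa_\C\setminus0$ with $\Ad_\gamma v_\tau=\tau(\chi(\gamma))v_\tau$ for all $\gamma$. Units have norm $\pm1$, so $\prod_\tau|\eta_{v_\tau}|$ is $\Gamma$-invariant. It is not identically zero, because a nonzero Killing field cannot vanish on an open set. Let $p$ be a maximum point, and put $v=\re\sum_\tau v_\tau/\eta_{v_\tau}(p)$. Then $d\eta_v(p)=0$, so $v$ vanishes at $p$ and $\eta_v(p)=0$. But $\eta_v(p)=[\K:\Q]$. This proves the claim.

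The projection $\pi:\Lambda_\Q\to\R$ is $\K$-linear and nonzero, hence injective. So $\Lambda\cap\fa=0$, which gives $A=\fa$ and $\Gamma_0=\Lambda$. Being a vector group acting properly, $A$ acts freely. Thus $\eta$ is a submersion, and $k:=\dim\fa=[\K:\Q]-1$ is at most $m$.

\emph{Step 4: $k=m$.} Choose a $\K$-linear left inverse $\pi':\R\to\Lambda_\Q$ of $\pi$. The maps $x\mapsto(\Ad_\gamma\oplus\chi(\gamma))x+\pi'(b(\gamma))$ define an affine action of $\Gamma$ on $\fa\oplus\R$, in which $\Lambda$ acts by its own translations. Take a smooth $\Gamma$-equivariant map $x_0:\tilde M\to\fa\oplus\R$, and put $x(p)=\int_{\mathbb T}(x_0(ap)-a)\,da$. This map is equivariant for both $\Gamma$ and $A\times\R$. It pulls a constant volume form back to a closed $(k+1)$-form $\Theta$, which is $\Gamma$-invariant up to sign.

All these objects descend to the covering $\tilde M/\ker\chi$ of $M$. Let $W$ be a nonempty level set of $\eta$ in this covering. The kernel of $\omega|_W$ is the tangent space of the orbits of $A\times\R$. So $\omega^{m-k}\wedge\Theta$ is a volume form on $W$. The distribution $\ker d\eta$ descends to the compact manifold $M$, so this form is uniformly comparable to the Riemannian volume for a metric lifted from $M$. If $k<m$, it has the bounded primitive $\beta=\alpha\wedge\omega^{m-k-1}\wedge\Theta$.

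The deck group $U$ is finitely generated abelian and permutes the level sets of $\eta$. These have uniformly bounded volume in a compact fundamental set. So $W$ is complete and has polynomial volume growth in the covering. Let $s$ be a smoothed distance function of the covering, with bounded gradient. Stokes' theorem gives
\[
0=\int_Wd(e^{-\eps s}\beta)\ge(c-C\eps)\int_We^{-\eps s},\qquad c>0,
\]
which is absurd for small $\eps$. Hence $k=m$ and $[\K:\Q]=n$.

\emph{Step 5: $L=\HH^m$.} The orbits of $A$ are Lagrangian, so the $(1,0)$-parts of a basis of $\fa$ form a commuting holomorphic frame on $L$. Integrating the dual frame gives a local biholomorphism $z:L\to\fa_\C$, with $z\circ a=z+a$ for $a\in A$ and $z\circ\gamma=\Ad_\gamma z+\mathrm{const}$. The map $\im z$ makes $L/A$ a simply connected affine manifold. The Hessian of $\varphi$ is a metric on it, which is complete because $\Gamma$ acts cocompactly by isometries. By (G), $z$ identifies $L$ with a tube $\fa+i\Omega$ over a convex domain $\Omega$.

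An element of $\ker\chi$ acts on $\Omega$ by a translation preserving the strictly convex function $\varphi$. This translation is trivial, so $\ker\chi=\Lambda$. Thus the free abelian group $U=\Gamma/\Lambda$ acts properly discontinuously and cocompactly on $\Omega$, and has rank $m=n-1$. By Dirichlet's theorem $\K$ is totally real. The maps $\Ad_\gamma$ are then simultaneously diagonal, and the squares in $U$ form a lattice in the group of positive diagonal matrices.

An element $\ne1$ of $U$ has no eigenvalue $1$, so it has a unique fixed point in $\fa$. All of $U$ fixes this point, and we take it as the origin. After changing signs of the coordinates $y_1,\dots,y_m$, the domain $\Omega$ meets the open orthant $\R_+^m$. The convex hull of an orbit of the squares in $\R_+^m$ is all of $\R_+^m$, so $\R_+^m\subset\Omega$. The function $\varphi+\sum\log y_j$ is invariant under the squares, hence bounded on $\R^m_+$. So $\varphi\to+\infty$ at each boundary point of $\R_+^m$, and $\Omega=\R_+^m$.

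Therefore $L=\HH^m$, and $\Gamma$ acts on $L\times\R$ by real affine maps with positive diagonal linear parts. Their determinant is $1$, since they preserve $\Lambda$. So $\Gamma$ is a cocompact lattice in $\mathsf S_n$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
It remains to show that the isomorphism is smooth for the original smooth structure of $M$. It is holomorphic on the leaves and takes $\xi$ to $\pa_t$. So it suffices to show that $\xi$ is smooth. By construction $\xi$ is of class $\mathcal C^{l-1}$. Let $\xi'$ be the field obtained from another value of $l$. Both fields satisfy $\xi t=\xi't=1$ and have CR flows. Hence on $\HH^m\times\R$ we have $\xi'-\xi=2\re\sum v^j\pa_{z_j}$, with $v^j$ holomorphic in $z$. The field $e^\varphi(\xi'-\xi)$ is $\Gamma$-invariant, so it is bounded for the Poincar\'e metric. This means that $|v^j|\le Cy_j\cdot y_1\cdots y_m$. Thus $v^j$ has zero boundary values at $y_1=0$, and so it vanishes. Hence $\xi$ does not depend on $l$, and it is smooth.
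\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $M'$ be the model of dimension $2n+1$ attached in the introduction to a totally real field $\K'$ of degree $n+1$. Since $M'$ carries a positive CR line bundle, it has a CR embedding of class $\mathcal C^k$ into some $\C\mathbb P^d$ \cite{OS,HM}. The hyperplanes tangent to a leaf form a $\mathcal C^1$ image of a manifold of dimension $(2n+1)+2(d-n-1)=2d-1$. So some hyperplane is transverse to all leaves. It meets $M'$, since otherwise $M'\subset\C^d$, contrary to the maximum principle.

Let $M''$ be a component of the intersection. It is a compact coorientable Levi-flat CR manifold of class $\mathcal C^k$ and dimension $2n-1$. Its normal bundle is the restriction of that of $M'$, hence positive. The derivatives of its holonomy along loops in leaves lie in $\K'$. For a model $M_\Gamma$ of dimension $2n-1$, these derivatives make up $\chi(\Gamma)$, because each $\gamma$ with $\chi(\gamma)\ne1$ preserves a leaf of $\HH^{n-1}\times\R$. By Proposition \ref{model} they generate a field of degree $n$. Such a field is not contained in $\K'$, since $n$ does not divide $n+1$. These derivatives are invariants of $\mathcal C^1$-conjugacy, so the proposition follows.
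\end{proof}

\end{document}
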